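\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Hom}{Hom}
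\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Disc}{Disc}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Vanishing cycles, hypersurface singularities, and spherical twist groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an isolated hypersurface singularity adjacent to the Fermat cubic in sufficiently many variables. We show that (a) the fundamental group of the discriminant complement of $f$ has no faithful representation by spherical twists of dimension at least $2$, on any category over any field, and (b) in characteristic zero, the group generated by the twists about the vanishing cycles of $f$ is neither finitely presented nor residually finite. This answers negatively the categorical form of Sullivan's question on the injectivity of monodromy, whose answer is positive for simple singularities. Both results come from one sequence of pairs of vanishing cycles, indexed by the integers, in which the twists about the $r$-th pair commute exactly when $r$ is nonzero in the coefficient field.
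\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C^n\to\C$ be a germ with an isolated singularity, let $M(f)$ be its Milnor fiber, and let $V_f$ be the base of its versal deformation. The smooth fibers form a bundle over the complement of the discriminant, and the group
\[
\pi_f=\pi_1(V_f\setminus\Disc)
\]
is the source of every monodromy representation attached to $f$. It is generated by \emph{meridians}, the loops that encircle a nodal fiber once. Each meridian determines a \emph{vanishing cycle}, a Lagrangian sphere in $M(f)$, and its monodromy is the Dehn twist about this sphere. For a simple singularity, $\pi_f$ is the Artin group of the corresponding $ADE$ type. In general one would like to understand $\pi_f$ by finding something on which it acts faithfully.

For plane curves, Sullivan asked whether the action on the Milnor fiber up to isotopy already does this \cite{AC}. It does in types $A$ and $D$ \cite{PV}. Wajnryb \cite{Waj} showed that it does not in types $E_6,E_7,E_8$, and indeed that these Artin groups have no faithful representation by Dehn twists on any surface. Portilla Cuadrado and Salter \cite{PS} identified the image as a framed mapping class group, and deduced that the action is unfaithful for all plane curve singularities of genus at least $7$ outside of types $A$ and $D$.

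Symplectic topology offers a remedy. In higher dimensions, vanishing cycles are \emph{spherical objects} of the Fukaya category, and Dehn twists act as the \emph{spherical twists} of Seidel--Thomas \cite{ST}. Adding squares of new variables to $f$ leaves $\pi_f$ unchanged, so there is such an action in every large dimension. These actions see what surfaces miss. They are faithful in type $A$ by Khovanov--Seidel \cite{KS} and Seidel--Thomas \cite{ST}, and in all types $ADE$ by Brav--Thomas \cite{BT}, Qiu--Woolf \cite{QW} and Nordskova--Volkov \cite{NV}. It is natural to hope that every $\pi_f$ is a group of spherical twists.

We find that this is false, and that no choice of category, dimension or field repairs it. Write $C_m=x_1^3+\dots+x_m^3$. Throughout the paper, $m\ge3$ is a fixed integer, supplied by Proposition \ref{prop:main}. The singularities adjacent to $C_m$ include all Brieskorn--Pham singularities with at least $m$ exponents greater than $2$, all singularities in at least $m$ variables of multiplicity greater than $m$, and everything obtained from these by adding squares. Our conventions on categories are in Section \ref{sec:twists}.

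\begin{maintheorem}\label{thm:A}
Let $f$ be adjacent to $C_m$. Let $\cC$ be a category over a field $k$, let $N\ge2$, and let
\[
\rho:\pi_f\to\Aut(\cC)
\]
be a homomorphism sending meridians to twists about $N$-spherical objects. Then $\rho$ is not injective.
\end{maintheorem}

We turn to the image. The \emph{categorical monodromy group} $\Gamma_f(k)$ is the group of autoequivalences of the derived Fukaya category $\cF(M(f);k)$ generated by the twists about the vanishing cycles. It is finitely generated, and for a simple singularity in at least three variables it is an Artin group. Our second result shows that in characteristic zero it is in general a much wilder object.

\begin{maintheorem}\label{thm:B}
Let $f$ be adjacent to $C_m$, and let $k$ have characteristic zero. Then $\Gamma_f(k)$ is not finitely presented. It is also not residually finite, and hence is not linear over any field.
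\end{maintheorem}

\para{Symplectic monodromy} The relations that we find do not hold among the Dehn twists themselves.

\begin{maincor}\label{cor:C}
Let $f$ be adjacent to $C_m$, and let $k$ be a field. There are two vanishing cycles in $M(f)$ such that the commutator of their Dehn twists is nontrivial in $\pi_0\Symp(M(f),\partial M(f))$, but fixes the isomorphism class in $\cF(M(f);k)$ of every closed exact Lagrangian brane.
\end{maincor}

\para{Dependence on the characteristic} All three statements follow from the next one. A \emph{spherical action} is an action of $\pi_f$ on isomorphism classes of spherical objects in which meridians act by twists. \emph{Nondegeneracy} is a mild condition that holds for Fukaya categories over every field (Definition \ref{def:action} and Lemma \ref{lem:fukaya}). We write $S(t)$ for the spherical object attached to a meridian $t$.

\begin{maintheorem}\label{thm:D}
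Let $f$ be adjacent to $C_m$. There are meridians $u_r,v_r\in\pi_f$, for $r\in\Z$, satisfying
\begin{equation}\label{eq:rec}
u_{r-1}u_r=u_ru_{r+1},\qquad v_{r-1}v_r=v_rv_{r+1},
\end{equation}
with the following property. In every nondegenerate spherical action over a field $k$, the graded vector space $\Hom^*(S(u_r),S(v_r))$ is, up to shift, the cohomology of the two-term complex $k\xrightarrow{\;r\;}k$. The actions of $u_r$ and $v_r$ commute if and only if $r\ne0$ in $k$.
\end{maintheorem}

In particular, every prime occurs as torsion in the integral Floer cohomology of the vanishing cycles of a single singularity.

\para{Limitations} The integer $m$ is effectively computable but large, and we do not optimize it. We do not decide whether categorical monodromy is faithful for plane curve singularities. Nor do we decide whether $\pi_f$ acts faithfully with integer coefficients once sufficiently many squares have been added to $f$.

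\para{Related work} The argument uses L\"onne's presentation of $\pi_{C_m}$ \cite{Lon} and the relation between twists and mutations in \cite[Section 5]{Sei}. For the complex Fukaya category of $C_m$, the algebra in Proposition \ref{prop:rigid} was computed by Futaki--Ueda \cite{FU}; we observe that the relations in the group force the same answer in every category. Recovering Floer ranks from relations among twists, as in Lemma \ref{lem:rank}, follows Keating \cite{Kea}. Extension groups over the incidence algebra of a poset are given by the cohomology of its intervals, and so depend on the characteristic; this is due to Cibils \cite{Cib} and Igusa--Zacharia \cite{IZ}. Fukaya categories that are sensitive to the characteristic appear in \cite{AS,SW}. In a different direction, Salter \cite{Sal} has shown that a topological refinement of monodromy, the embedded monodromy, can fail to be injective for linear systems of curves.

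\para{Outline of the argument} L\"onne's generators for $\pi_{C_m}$ are indexed by the subsets of $\{1,\dots,m\}$. In Section \ref{sec:rigid} we show that in any nondegenerate spherical action, the corresponding objects reproduce the incidence algebra of this lattice of subsets. Every finite poset embeds in such a lattice. Mutations of the projective modules of a poset can be computed over $\Z$, and they then describe all spherical actions at once.

In Section \ref{sec:poset} we build a poset whose mutations contain two copies of the sequence of line bundles $\cO(r)$ on $\PP^1_\Z$. Between the two copies we insert the face poset of a simplicial complex. This allows us to prescribe the morphisms from the first copy to the second by a sheaf on $\PP^1\times\PP^1$. For the structure sheaf of the doubled diagonal, the relevant complex is multiplication by the first Chern class of $\cO(r)$, which is the integer $r$.

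The main theorems are deduced in Section \ref{sec:proofs}. Sections \ref{sec:sing} and \ref{sec:twists} contain the background on singularities and spherical twists.

\section{Singularity theory}\label{sec:sing}

\subsection{Meridians and adjacency}
We refer to \cite{AGV} for the following. The group $\pi_f$ is generated by finitely many meridians, and all meridians are conjugate. It is unchanged, together with its meridians, when squares of new variables are added to $f$. So are the intersection numbers of vanishing cycles modulo $2$.

We say that $f$ is \emph{adjacent} to $g$ if arbitrarily small deformations of $f$ have a singular point equivalent to $g$ plus a sum of squares. Openness of versality then gives a homomorphism $\pi_g\to\pi_f$. It takes meridians to meridians and preserves the intersection numbers modulo $2$ of the associated vanishing cycles.

To check the examples from the introduction, put $g=C_m+x_{m+1}^2+\dots+x_n^2$. If $f$ is a Brieskorn--Pham polynomial whose first $m$ exponents exceed $2$, then $f+\varepsilon g$ is equivalent to $g$, one variable at a time. Every monomial of degree $m+1$ lies in the product of the Jacobian ideal of $g$ with the square of the maximal ideal, so $g$ is $m$-determined. Hence $f+\varepsilon g$ is also equivalent to $g$ whenever $f$ has multiplicity greater than $m$.

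\subsection{The Fermat cubic}
Let $\cB$ be the poset of subsets of $\{1,\dots,m\}$. The Dynkin diagram of $C_m$ in Pham's basis has vertex set $\cB$. Two distinct vanishing cycles of this basis have intersection number $\pm1$ if their indices are comparable, and $0$ otherwise.

\begin{theorem}[L\"onne \cite{Lon}]\label{thm:lonne}
The group $\pi_{C_m}$ has a presentation whose generators are the meridians $t_i$, $i\in\cB$, of Pham's basis, and whose relations are
\begin{align*}
t_it_j&=t_jt_i&&\text{if $i$ and $j$ are incomparable},\\
t_it_jt_i&=t_jt_it_j&&\text{if }i<j,\\
t_it_jt_lt_i&=t_jt_lt_it_j&&\text{if }i<j<l.
\end{align*}
\end{theorem}

The opposite convention for ordering the basis, or for composing loops, gives the same presentation after each subset is replaced by its complement. The second relation gives $t_j^{-1}t_it_j=t_it_jt_i^{-1}$, so the third is equivalent to
\begin{equation}\label{eq:triangle}
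[\,t_i,\ t_jt_lt_j^{-1}\,]=1\qquad(i<j<l).
\end{equation}
From now on $f$ is adjacent to $C_m$, and $t_i$ also denotes the image of $t_i$ in $\pi_f$.

\section{Spherical twists and spherical actions}\label{sec:twists}

\subsection{Spherical twists}
A \emph{category over $k$} will mean the homotopy category $\cC$ of a pretriangulated dg category over $k$, such that
\[
h(X,Y):=\dim_k\Hom^*(X,Y)
\]
is finite for all objects $X,Y$. The group $\Aut(\cC)$ consists of the exact autoequivalences up to natural isomorphism. We write $X\sim Y$ if $X$ is isomorphic to a shift of $Y$.

Fix $N\ge2$. An object $S$ is \emph{$N$-spherical} if $\Hom^*(S,S)=k\oplus k[-N]$ and the composition
\[
\Hom^{N-j}(X,S)\otimes\Hom^j(S,X)\to\Hom^N(S,S)
\]
is a perfect pairing for all $X$ and $j$. The \emph{twist} about $S$ is
\[
T_S(X)=\Cone\big(\RHom(S,X)\otimes S\to X\big).
\]
We use the following facts from \cite[Section 2]{ST}. The functor $T_S$ is an autoequivalence, with
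\[
T_S^{-1}(X)=\Cone\big(X\to\RHom(X,S)^\vee\otimes S\big)[-1].
\]
It depends only on $S$ up to shift, and $T_SS\cong S[1-N]$. For spherical $S,S'$ there is an isomorphism $T_ST_{S'}T_S^{-1}\cong T_{T_SS'}$. In particular, $T_S$ and $T_{S'}$ commute in $\Aut(\cC)$ if $h(S,S')=0$.

Let $\cS$ be a set of isomorphism classes of $N$-spherical objects that is closed under shifts and under $T_S^{\pm1}$ for $S\in\cS$.

\begin{lemma}\label{lem:rank}
Let $S,S'\in\cS$ with $S\not\sim S'$, and regard $T_S,T_{S'}$ as permutations of $\cS$.
\begin{enumerate}
\item These permutations are distinct.
\item If they commute, then $h(S,S')=0$.
\item If they satisfy the braid relation, then $h(S,S')=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=h(S,S')=h(S',S)$. Suppose first that $h=0$. Then $T_{S'}S\cong S\not\cong T_SS$, so the permutations are distinct. Since they commute, they do not satisfy the braid relation.

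Now suppose that $h>0$, and consider the composition
\[
\Hom^*(S',S)\otimes\Hom^*(S,S')\to\Hom^*(S,S).
\]
Its image contains the part of degree $N$, by sphericality. It does not contain the identity: otherwise $S$ would be a retract of a shift of $S'$, and $\Hom^0(S',S')=k$ would give $S\sim S'$. So the composition has rank one, and the triangle defining $T_{S'}S$ gives
\[
h(S,T_{S'}S)=(h^2-1)+(2-1)=h^2.
\]
As $h^2\ne2$, we have $T_{S'}S\not\sim S$. This proves (1). If the permutations commuted, then $S$ and $T_{S'}S$ would have the same twist on $\cS$, contrary to (1). This proves (2). Finally, the braid relation says that $T_ST_{S'}$ conjugates $T_S$ to $T_{S'}$. By (1), $T_ST_{S'}S\sim S'$, and therefore
\[
h^2=h(S,T_{S'}S)=h(T_SS,T_ST_{S'}S)=h.\qedhere
\]
\end{proof}

\begin{definition}[Spherical action, nondegenerate]\label{def:action}
A \emph{spherical action over $k$} is an action of $\pi_f$ on a set $\cS$ as above, in which every meridian $t$ acts as the twist about some $S(t)\in\cS$. It is \emph{nondegenerate} if $S(t_i)\not\sim S(t_j)$ for all distinct $i,j\in\cB$.
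\end{definition}

By Lemma \ref{lem:rank}(1), the object $S(t)$ is unique up to shift, and
\begin{equation}\label{eq:conj}
S(s^{\pm1}ts^{\mp1})\sim T_{S(s)}^{\pm1}S(t)
\end{equation}
for meridians $s,t$. A homomorphism $\rho$ as in Theorem \ref{thm:A} gives a spherical action on the set of all $N$-spherical objects.

\subsection{The Fukaya category}\label{sec:fukaya}
The Milnor fiber $M(f)$ is a Liouville domain with trivial canonical bundle, of complex dimension $N=n-1\ge2$. Symplectic parallel transport gives a homomorphism
\[
\pi_f\to\pi_0\Symp(M(f),\partial M(f))
\]
that sends each meridian to the Dehn twist $\tau_V$ about its vanishing cycle $V$ \cite{Arn,KS,Kea}. We grade these symplectomorphisms so that the grading is trivial near the boundary.

We need the following facts about the derived Fukaya category $\cF(M(f);k)$ from \cite{Sei}. A graded vanishing cycle $V$ is an $N$-spherical object, and $\tau_V(L)\cong T_V(L)$ for every closed exact Lagrangian brane $L$ \cite[Corollary 17.17]{Sei}. Thus the graded vanishing cycles carry a spherical action over $k$, which we call the \emph{Fukaya action}. Moreover, the Floer complexes of vanishing cycles and their products are obtained from finitely generated free complexes over $\Z$ by extension of scalars.

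\begin{lemma}\label{lem:fukaya}
The Fukaya action over any field is nondegenerate. In particular, the elements $t_i\in\pi_f$ are distinct.
\end{lemma}

\begin{proof}
Write $S_i=S(t_i)$. The parity of $h(S_i,S_j)$ is that of the intersection number, so it is odd exactly when $i$ and $j$ are distinct and comparable. Given $i\ne j$, it suffices to find $l$ for which $h(S_l,S_i)$ and $h(S_l,S_j)$ have different parities.

If $i$ and $j$ are comparable, take $l=i$. If they are incomparable and one of them, say $i$, has at least two elements, take $l=\{x\}$ with $x\in i\setminus j$. If $i=\{x\}$ and $j=\{y\}$, take $l=\{x,z\}$ with $z\ne x,y$.
\end{proof}

\section{From spherical actions to posets}\label{sec:rigid}

\subsection{Posets and mutations}
Let $\cP$ be a finite poset. For $q\in\cP$, let $P_q$ be the representable contravariant functor from $\cP$ to abelian groups. Thus $P_q(p)=\Hom(P_p,P_q)$ is $\Z$ if $p\le q$, and is zero otherwise. Let $\cD(\cP)$ be the homotopy category of bounded complexes of finite sums of the $P_q$, and let $\cD(\cP;k)$ be its analogue over $k$.

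A sequence $(E_1,\dots,E_e)$ in $\cD(\cP)$ is \emph{exceptional} if $\RHom(E_a,E_a)\simeq\Z$ and $\RHom(E_b,E_a)\simeq0$ for $a<b$. The $P_p$, listed in any linear extension of $\cP$, form the \emph{standard sequence}. A \emph{mutation} replaces two consecutive terms $(E,E')$ by $(L_EE',E)$ or by $(E',R_{E'}E)$, where
\[
L_EE'=\Cone(W\otimes E\to E'),\qquad R_{E'}E=\Cone(E\to W^\vee\otimes E')[-1],\qquad W=\RHom(E,E').
\]
Mutations preserve exceptional sequences, the two kinds are mutually inverse, and both commute with extension of scalars.

Suppose now that $\cP\subset\cB$ carries the induced order. Label the term $P_p$ of the standard sequence by the meridian $t_p$. If $(E,E')$ has labels $(s,s')$, label its two mutations by $(ss's^{-1},s)$ and $(s',s'^{-1}ss')$, respectively.

\begin{definition}[Reachable]
A labeled exceptional sequence is \emph{reachable} if it is obtained from the standard sequence by mutations, shifts of terms, and deletions of terms.
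\end{definition}

\subsection{Rigidity}
For the rest of this section, fix a nondegenerate spherical action on objects of a category $\cC$ over $k$, and write $S_i=S(t_i)$.

\begin{proposition}\label{prop:rigid}
Let $\cP\subset\cB$, and fix a linear extension of $\cP$. After shifting the $S_i$, there is an exact functor $\iota:\cD(\cP;k)\to\cC$ with $\iota P_p\cong S_p$, which induces an isomorphism
\[
\Hom^*(P_p,P_q)\to\Hom^*(S_p,S_q)
\]
whenever $p$ strictly precedes $q$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:lonne} and Lemma \ref{lem:rank}, we have $h(S_i,S_j)=0$ if $i,j$ are incomparable, and $h(S_i,S_j)=1$ if $i<j$.

Let $i<j<l$. Since $m\ge3$, there is a fourth element $x\in\cB$ comparable with all three. Then $h(S_x,S_i)$ is odd and $h(S_x,T_{S_j}S_l)$ is even, so $S_i\not\sim T_{S_j}S_l$. By \eqref{eq:triangle} and Lemma \ref{lem:rank}(2), it follows that $h(S_i,T_{S_j}S_l)=0$. This says that the composition
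\[
\Hom^*(S_j,S_l)\otimes\Hom^*(S_i,S_j)\to\Hom^*(S_i,S_l)
\]
is an isomorphism.

For $j\ne\emptyset$, shift $S_j$ so that $\Hom^*(S_\emptyset,S_j)$ lies in degree zero, and choose a generator $e_{\emptyset j}$. For $\emptyset<i<j$ there is then a unique generator $e_{ij}$ of $\Hom^*(S_i,S_j)$ with $e_{ij}e_{\emptyset i}=e_{\emptyset j}$, and it has degree zero. Uniqueness gives $e_{jl}e_{ij}=e_{il}$.

Now form the directed dg subcategory on the $S_p$, $p\in\cP$. It retains the full morphism complex from $S_p$ to $S_q$ when $p$ strictly precedes $q$, the scalar endomorphisms of each object, and nothing else. Its cohomology is the $k$-linear category spanned by $\cP$, concentrated in degree zero. By truncation it is quasi-isomorphic to its cohomology. Passing to twisted complexes gives $\iota$.
\end{proof}

\begin{proposition}\label{prop:transport}
Let $(E_1,\dots,E_e)$ be a reachable sequence in $\cD(\cP)$, with labels $(s_1,\dots,s_e)$. For $a<b$ there is an isomorphism, up to shift,
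\[
\Hom^*(S(s_a),S(s_b))\cong H^*\big(\RHom(E_a,E_b)\otimes^L_\Z k\big).
\]
\end{proposition}

\begin{proof}
Extend scalars to $k$. We show that $\iota E_a\sim S(s_a)$ for all $a$, and that $\iota$ is an isomorphism on $\Hom^*(E_a,E_b)$ for $a<b$. This holds for the standard sequence, and is preserved by shifts and deletions.

Consider the mutation of $(E,E')$ to $(L_EE',E)$. Since $\iota$ preserves $W=\RHom(E,E')$, we have $\iota L_EE'\cong T_{\iota E}\,\iota E'$. This agrees with the new label, by \eqref{eq:conj}. The five lemma shows that $\iota$ preserves the morphisms to $L_EE'$ from earlier terms, and those from $L_EE'$ to terms later than $E$.

It remains to treat morphisms from $L_EE'$ to $E$. The complex $\RHom(L_EE',E)$ is the fiber of the map $0\to W^\vee$. The complex $\RHom(\iota L_EE',\iota E)$ is the fiber of
\[
\RHom(\iota E',\iota E)\to W^\vee\otimes\RHom(\iota E,\iota E).
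\]
The comparison between them is induced by the unit $k\to\RHom(\iota E,\iota E)$, whose cone is $k[-N]$. The cone of the comparison is therefore the fiber of
\[
\RHom(\iota E',\iota E)\to W^\vee[-N].
\]
This map is a quasi-isomorphism because $\iota E$ is spherical.

The other mutation is dual. There $\iota R_{E'}E\cong T_{\iota E'}^{-1}\,\iota E$, and the same computation, using that $\iota E'$ is spherical, applies to $\RHom(E',R_{E'}E)$.
\end{proof}

\section{Constructing the poset}\label{sec:poset}

The goal of this section is the following statement, which fixes the value of $m$.

\begin{proposition}\label{prop:main}
There are an integer $m\ge3$, a subposet $\cP\subset\cB$, and reachable pairs $(E_r,E_r')$ in $\cD(\cP)$, for $r\in\Z$, with the following properties.
\begin{enumerate}
\item Their labels $(u_r,v_r)$ satisfy \eqref{eq:rec}.
\item Up to shift, $\RHom(E_r,E_r')$ is quasi-isomorphic to $\Z\xrightarrow{\;r\;}\Z$.
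\end{enumerate}
\end{proposition}

Any finite poset $\cP$ embeds in the poset of its own subsets, with the induced order, by $p\mapsto\{x:x\le p\}$. We may therefore construct $\cP$ abstractly and take $m=|\cP|$.

\subsection{The doubled diagonal}
We work with the projective line over $\Z$. Let $I$ be the ideal of the diagonal in $\PP^1\times\PP^1$, and let $\Delta_2$ be the subscheme defined by $I^2$. Since $I/I^2=\Omega^1_{\PP^1}\cong\cO(-2)$, there are exact sequences
\begin{equation}\label{eq:diag}
0\to\Omega^1_{\PP^1}(i+j)\to\cO_{\Delta_2}(i,j)\to\cO_{\PP^1}(i+j)\to0.
\end{equation}

\begin{lemma}\label{lem:diag}
If $i+j\ge1$, then $R\Gamma(\cO_{\Delta_2}(i,j))$ is a finitely generated free abelian group in degree zero. For every $r\in\Z$, the complex $R\Gamma(\cO_{\Delta_2}(-r,r))$ is quasi-isomorphic to $\Z\xrightarrow{\;r\;}\Z$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:diag}. For the second, we must compute the connecting map
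\[
\Z=H^0(\PP^1,\cO)\to H^1(\PP^1,\Omega^1)=\Z.
\]
Let $x,y$ be affine coordinates on the two factors. On the overlap of the two standard charts of $\Delta_2$, the transition function of $\cO(-r,r)$ is
\[
(y/x)^r\equiv1+r\,\frac{y-x}{x}\pmod{I^2}.
\]
So the image of $1$ is represented by the cocycle $\pm r\,dx/x$. The class of $dx/x$ generates $H^1(\PP^1,\Omega^1)$.
\end{proof}

\subsection{Line bundles as mutations}\label{sec:crown}
Let $\cK=\{a,b,c,d\}$ be the poset in which each of $a,b$ is smaller than each of $c,d$, with no other relations. In $\cD(\cK)$ put
\[
M_0=P_a,\qquad M_1=\Cone\big(P_b\xrightarrow{(1,-1)}P_c\oplus P_d\big).
\]
Up to shift, $M_1$ is $R_{P_d}R_{P_c}P_b$. Hence $(M_0,M_1)$ is obtained from $(P_a,P_b,P_c,P_d)$ by mutations, shifts and deletions. We have $\RHom(M_0,M_1)=\Z^2$, with basis given by the maps $P_a\to P_c$ and $P_a\to P_d$.

Let $x_0,x_1$ be homogeneous coordinates on $\PP^1$. Define a functor $\kappa$ on the $P_p$ by
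\[
\kappa P_a=\cO,\qquad\kappa P_b=\kappa P_c=\kappa P_d=\cO(1).
\]
It sends the morphisms given by $a<c$ and $a<d$ to $x_0$ and $x_1$, and those given by $b<c$ and $b<d$ to the identity. Extend $\kappa$ to complexes. Then $\kappa M_0=\cO$ and $\kappa M_1\cong\cO(1)$, and the basis above is sent to $x_0,x_1$. Therefore $\kappa$ is fully faithful on the triangulated subcategory generated by $M_0$ and $M_1$.

The Euler sequence
\[
0\to\cO(r-1)\to\cO(r)^{\oplus2}\to\cO(r+1)\to0
\]
shows that $L_{\cO(r)}\cO(r+1)\sim\cO(r-1)$. Repeated mutation of $(M_0,M_1)$ in both directions thus produces objects $M_r$, for $r\in\Z$, with
\begin{equation}\label{eq:helix}
\kappa M_r\cong\cO(r),\qquad L_{M_r}M_{r+1}\sim M_{r-1}.
\end{equation}

For $M,M'\in\cD(\cK)$, set
\[
G(M,M')=R\Gamma\big(((\kappa M)^\vee\boxtimes\kappa M')|_{\Delta_2}\big).
\]
By Lemma \ref{lem:diag}, each $G(P_p,P_{p'})$ is a finitely generated free abelian group $F(p,p')$ in degree zero. These groups form a covariant functor $F$ on the poset $\cK^{\mathrm{op}}\times\cK$. The same lemma gives
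\begin{equation}\label{eq:G}
G(M_r,M_r)\simeq\big(\Z\xrightarrow{\;r\;}\Z\big).
\end{equation}
To be precise, the assertion about $G(P_p,P_{p'})$ requires total degree at least $1$, and so we now twist the second factor by $\cO(2)$. That is, \emph{from here on we use the definition}
\begin{equation}\label{eq:Gdef}
G(M,M')=R\Gamma\big(((\kappa M)^\vee\boxtimes(\kappa M')(2))|_{\Delta_2}\big),\qquad F(p,p')=H^0G(P_p,P_{p'}).
\end{equation}
The total degrees that occur on the $P_p$ are then $1$, $2$ and $3$. So $G(P_p,P_{p'})$ is the finitely generated free group $F(p,p')$ in degree zero, and \eqref{eq:G} becomes
\begin{equation}\label{eq:G2}
G(M_r,M_{r-2})\simeq\big(\Z\xrightarrow{\;r\;}\Z\big).
\end{equation}

\subsection{From the functor to a simplicial complex}

\begin{lemma}\label{lem:realize}
There is a finite simplicial complex $X$, with full subcomplexes $Y_p$ and $Z_p$ for $p\in\cK$, such that:
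\begin{enumerate}
\item $Y_p$ decreases with $p$, and $Z_p$ increases with $p$;
\item the reduced homology of $Y_p\cap Z_{p'}$ is concentrated in degree $3$, where it is isomorphic to $F(p,p')$, naturally in $(p,p')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mathcal T=\cK^{\mathrm{op}}\times\cK$. For an element $t$ of a poset, let $Q_t$ be the covariant functor equal to $\Z$ on the elements $\ge t$ and to zero elsewhere. A functor $H$ on a poset with no chain of three elements has the natural resolution
\[
0\to\bigoplus_{s<t}Q_t\otimes H(s)\to\bigoplus_sQ_s\otimes H(s)\to H\to0.
\]
Apply this to $F$ in each variable. Since the values of $F$ are free, we obtain a resolution
\[
0\to D_5\to D_4\to D_3\to F\to0
\]
in which each $D_j$ is a finite sum of functors $Q_t$ with $t\in\mathcal T$.

Starting from a point, we attach one $j$-cell with \emph{label} $t$ for each summand $Q_t$ of $D_j$. Let $X_t$ be the union of the base point and the cells with label at most $t$. A cell with label $t$ will be attached to $X_t$, with cellular boundary as prescribed by the resolution.

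The $3$-cells form a wedge of spheres, so the $4$-cells can be attached as required. The $4$-skeleton of $X_t$ is then $2$-connected, and so its Hurewicz map $\pi_4\to H_4$ is surjective. The prescribed boundary of a $5$-cell with label $t$ is a cycle in this skeleton, so the $5$-cells can be attached as well.

The reduced cellular chain complex of $X_t$ is now $D_*(t)$, naturally in $t$. Let $Y_p$ consist of the base point and the cells whose label has first coordinate $\ge p$ in $\cK$. Let $Z_{p'}$ consist of the base point and the cells whose label has second coordinate $\le p'$. Then $Y_p\cap Z_{p'}=X_{(p,p')}$.

Finally, we may use simplicial attaching maps and simplicial mapping cones throughout. One barycentric subdivision makes all of the subcomplexes full.
\end{proof}

\begin{construction}[The poset]
Let $\cQ$ be the poset of nonempty simplices of $X$, and let $\cK'$ be a second copy of $\cK$. Put
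\[
\cP=\cK\sqcup\cQ\sqcup\cK'.
\]
The three pieces keep their own orders. For $p\in\cK$, $q\in\cQ$ and $p'\in\cK'$, we declare that
\begin{itemize}
\item $p<q$ if the simplex $q$ has a vertex in $Y_p$;
\item $q<p'$ if $q$ is contained in $Z_{p'}$;
\item $p<p'$ in all cases.
\end{itemize}
This relation is transitive by Lemma \ref{lem:realize}(1). Choose a linear extension that lists $\cK$, then $\cQ$, then $\cK'$, with each copy of $\cK$ in the order $a,b,c,d$.
\end{construction}

For $x\in\cP$ and $p'\in\cK'$, put
\[
\cQ(x,p')=\{q\in\cQ: x\le q<p'\}.
\]
If $p\in\cK$, then $\cQ(p,p')$ contains the face poset of $Y_p\cap Z_{p'}$. Because $Y_p$ is full, $q\mapsto q\cap Y_p$ is an order-preserving retraction onto this face poset, and $q\cap Y_p\le q$. The inclusion is therefore a homotopy equivalence of order complexes. Hence, naturally in $(p,p')$,
\begin{equation}\label{eq:interval}
\widetilde H_3(\cQ(p,p'))\cong F(p,p'),\qquad\widetilde H_j(\cQ(p,p'))=0\quad(j\ne3).
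\end{equation}

\subsection{Proof of Proposition \ref{prop:main}}
In the standard sequence of $\cP$, mutate the four terms $P_{p'}$, one after another, to the left past all of the $P_q$ with $q\in\cQ$. The resulting object $LP_{p'}$ is characterized by two properties. It receives a map from $P_{p'}$ whose cone is built from the $P_q$, and it satisfies $\RHom(P_q,LP_{p'})\simeq0$ for all $q\in\cQ$.

We claim that $LP_{p'}$ is the complex
\begin{equation}\label{eq:bar}
\cdots\to\bigoplus_{q_0<q_1<p'}P_{q_0}\to\bigoplus_{q_0<p'}P_{q_0}\to P_{p'}.
\end{equation}
Here the $q_j$ range over $\cQ$, and the differential is the alternating sum of the maps that omit one $q_j$. The first property is clear. For the second, evaluate \eqref{eq:bar} at $x\in\cP$. The result is zero unless $x\le p'$, in which case it is the augmented chain complex of the order complex of $\cQ(x,p')$. If $x\in\cQ$ and $x<p'$, this poset has least element $x$, so the complex is acyclic. This proves the claim.

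Formula \eqref{eq:bar} is functorial in $p'$, and so defines a dg functor $L:\cD(\cK')\to\cD(\cP)$. It is fully faithful. Indeed, $\RHom(P_q,LP_{p''})\simeq0$ and $\Hom(P_{p'},P_q)=0$ for $q\in\cQ$, so that
\[
\RHom(LP_{p'},LP_{p''})\simeq\RHom(P_{p'},LP_{p''})\simeq\RHom(P_{p'},P_{p''}).
\]

For $p\in\cK$, the complex $\RHom(P_p,LP_{p'})$ is the augmented chain complex of $\cQ(p,p')$. By \eqref{eq:interval}, these complexes form a complex of functors on $\cK^{\mathrm{op}}\times\cK$ whose only cohomology is $F$. The same is true of $G(P_p,P_{p'})$, by \eqref{eq:Gdef}. The two are therefore quasi-isomorphic as complexes of functors, up to shift. Extending to complexes of the $P_p$ and $P_{p'}$, we obtain, up to shift,
\begin{equation}\label{eq:compare}
\RHom(M,LM')\simeq G(M,M')\qquad(M\in\cD(\cK),\ M'\in\cD(\cK')).
\end{equation}

Now delete the $P_q$ from the sequence, and perform the moves of Section \ref{sec:crown} in each of the two remaining blocks. This shows that
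\[
(M_r,M_{r+1},LM_s,LM_{s+1})
\]
is reachable for all $r,s\in\Z$. Denote its labels by $(u_r,u_{r+1},w_s,w_{s+1})$. By \eqref{eq:helix} and the labeling rule,
\[
u_{r-1}=u_ru_{r+1}u_r^{-1},\qquad w_{s-1}=w_sw_{s+1}w_s^{-1}.
\]
Set $E_r=M_r$, $E_r'=LM_{r-2}$ and $v_r=w_{r-2}$. Then (1) holds, and (2) follows from \eqref{eq:compare} and \eqref{eq:G2}. \qed

\section{Kernels and images}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:D}}
Take the meridians $u_r,v_r$ of Proposition \ref{prop:main}. The description of $\Hom^*(S(u_r),S(v_r))$ follows from Proposition \ref{prop:transport}.

If $r\ne0$ in $k$, this space vanishes. The two twists then commute, even as functors.

If $r=0$ in $k$, the space is nonzero in two consecutive degrees. The endomorphisms of a spherical object lie in two degrees that differ by $N\ge2$, so $S(u_r)\not\sim S(v_r)$. By Lemma \ref{lem:rank}(2), the actions of $u_r$ and $v_r$ do not commute. \qed

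\medskip
We write $c_r=[u_r,v_r]\in\pi_f$. By Lemma \ref{lem:fukaya} and Theorem \ref{thm:D},
\begin{equation}\label{eq:nontrivial}
\text{for each prime $\ell$, the element $c_\ell$ acts nontrivially in the Fukaya action over $\F_\ell$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:A} and Corollary \ref{cor:C}}
Choose a prime $\ell$ that is nonzero in $k$, and suppose that $\rho$ is injective. The $t_i$ are distinct by Lemma \ref{lem:fukaya}, so the functors $\rho(t_i)$ are pairwise non-isomorphic. The spherical action given by $\rho$ is therefore nondegenerate. By Theorem \ref{thm:D}, we have $h(S(u_\ell),S(v_\ell))=0$, and so $\rho(c_\ell)=1$. But $c_\ell\ne1$ by \eqref{eq:nontrivial}. This proves Theorem \ref{thm:A}.

For the corollary, take the vanishing cycles of $u_\ell$ and $v_\ell$. The commutator of their Dehn twists is a nontrivial symplectic mapping class, by \eqref{eq:nontrivial}. Over $k$, it acts on branes as the commutator of two commuting twist functors. \qed

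\subsection{Proof of Theorem \ref{thm:B}}
Let $k$ have characteristic zero, and let $U_r,V_r\in\Gamma_f(k)$ be the twists about $S(u_r)$ and $S(v_r)$. By Theorem \ref{thm:D}, the commutator $[U_r,V_r]$ is trivial for $r\ne0$ and nontrivial for $r=0$.

\para{Failure of residual finiteness} By \eqref{eq:conj}, the $U_r$ and $V_r$ satisfy the recursion \eqref{eq:rec}. So $\alpha=U_rU_{r+1}$ and $\beta=V_rV_{r+1}$ are independent of $r$, and
\[
\alpha U_{r+1}\alpha^{-1}=U_rU_{r+1}U_r^{-1}=U_{r-1},\qquad\beta V_{r+1}\beta^{-1}=V_{r-1}.
\]
It follows that
\[
[\alpha^jU_0\alpha^{-j},\ \beta^jV_0\beta^{-j}]=[U_{-2j},V_{-2j}]=1\qquad(j\ne0).
\]
Given a finite quotient of $\Gamma_f(k)$, take $j$ to be its order. We see that the nontrivial element $[U_0,V_0]$ dies in this quotient. Thus $\Gamma_f(k)$ is not residually finite. Since it is finitely generated, Malcev's theorem shows that it is not linear.

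\para{Failure of finite presentability} Choose meridians $s_1,\dots,s_\mu$ that generate $\pi_f$, and let $L_1,\dots,L_\mu$ be their vanishing cycles, with chosen gradings. The free group $\Phi$ on the $s_b$ maps onto both $\pi_f$ and $\Gamma_f(k)$. The two resulting actions of $\Phi$ on isomorphism classes of graded vanishing cycles over $k$ agree. Every meridian lifts to a conjugate of a generator of $\Phi$, and this lift maps to the corresponding twist functor. Hence, for every prime $\ell$, the element $c_\ell$ has a lift in the kernel $R$ of $\Phi\to\Gamma_f(k)$.

We claim that each fixed $w\in R$ acts trivially in the Fukaya action over $\F_\ell$ for all but finitely many $\ell$. For each $b$, the branes $wL_b$ and $L_b$ are isomorphic over $k$. So the product
\[
HF^0(wL_b,L_b;\Z)\otimes HF^0(L_b,wL_b;\Z)\to HF^0(L_b,L_b;\Z)=\Z
\]
is nonzero. Let $n_b$ be a nonzero value that it takes on a pair of classes. If $\ell$ does not divide $n_b$, then over $\F_\ell$ the object $L_b$ is a retract of the spherical object $wL_b$, and so is isomorphic to it.

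Suppose that $\ell$ divides none of the $n_b$. Then $w$ fixes each $L_b$ in the Fukaya action over $\F_\ell$. Since $ws_bw^{-1}$ acts as the twist about $wL_b$, the action of $w$ commutes with that of every $s_b$. It also commutes with shifts. Every graded vanishing cycle is a shift of a translate of $L_1$, and so the claim follows.

If $\Gamma_f(k)$ were finitely presented, then $R$ would be the normal closure of finitely many elements. By the claim, all of $R$ would act trivially over $\F_\ell$ for every sufficiently large prime $\ell$. This contradicts \eqref{eq:nontrivial}. \qed

\end{document}
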